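\documentclass[12pt,fleqn,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ls}{\lesssim}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\x}{\langle x\rangle}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\Hat}{H_{\rm at}}
\newcommand{\tH}{\widetilde H}
\newcommand{\Ql}{Q_{\rm low}}
\newcommand{\Qh}{Q_{\rm high}}
\newcommand{\vac}{{\rm vac}}
\newcommand{\dG}{d\Gamma}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
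\newcommand{\av}[1]{[\![#1]\!]}

\begin{document}

\title[Completeness of Rayleigh Scattering]{Asymptotic Completeness of Rayleigh Scattering in Non-relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an atom or molecule weakly coupled to the quantized electromagnetic field, we prove that the mean number of photons stays bounded for all times and that scattering below the ionization threshold is asymptotically complete. The photons are massless and there is no infrared cut-off. We assume Fermi's golden rule for the excited levels in the energy range considered. Below the first excited level this assumption is void.
\end{abstract}

\maketitle

\section{Introduction}

An atom coupled to radiation, with too little energy for ionization, is expected to settle in its ground state while the emitted photons move away freely. This property is called {\it asymptotic completeness of Rayleigh scattering}. Faupin and Sigal \cite{FS} derived it from the hypothesis that the mean number of photons stays bounded along the evolution. That hypothesis is delicate because photons are massless, so conservation of energy does not forbid the emission of infinitely many soft ones. It was verified for the spin-boson model in \cite{DK}. To our knowledge it has remained open for atoms in the standard model of non-relativistic quantum electrodynamics; see \cite{GK} for a recent account.

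In this paper, we prove the photon number bound for that model at small coupling. The same estimate yields asymptotic completeness directly, so we do not rely on the conditional results. This estimate resembles the self-improving propagation estimates by which the maximal speed bound for Schr\"odinger equations was obtained in \cite{APSS}.

One step of the proof has a counterpart in the theory of gapped spin systems \cite{Yar,BHM}. There, a local perturbation is transformed until it annihilates the unperturbed ground state, after which it is controlled by the local excitations. Our system has no gap. What replaces the gap is that photons spend only a finite time near the atom.

Section \ref{sec:results} contains the model and the two main theorems. In Section \ref{sec:gs} we study the ground state, and in Section \ref{sec:dress} we transform it into the bare one. The main propagation estimate is proved in Section \ref{sec:prop} and the theorems in Section \ref{sec:proofs}. Appendix \ref{sec:comm} contains the commutator estimates.

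We write $A\ls B$ if $A\le CB$ with $C$ independent of the coupling constant $g$, of time, of the vectors involved and of the scale and spectral parameters $n,\sigma,\om,z$.

\section{The problem and results}\label{sec:results}

The matter consists of $\nu$ spinless electrons with Hamiltonian $\Hat=p^2+V(x)$ on $L^2(\R^{3\nu})$, where $x=(x_1,\dots,x_\nu)$ and $p=-i\nabla$. We assume:
\begin{itemize}
\item[(V)] $V$ is real and $\Delta$-bounded with relative bound $<1$. The bottom of the spectrum of $\Hat$, normalized to be $0$, is a simple eigenvalue with normalized eigenfunction $\varphi_0$, and $\Sigma:=\inf\sigma_{\rm ess}(\Hat)>0$.
\end{itemize}
Coulomb potentials of fixed nuclei are allowed. If $V$ is permutation invariant, one may work throughout in the symmetric or the antisymmetric subspace.

Let $\cF$ be the bosonic Fock space over $L^2(\R^3\times\{1,2\})$, with vacuum $\vac$. The variable $k$ includes the polarization index, and $\om=|k|$. We set $H_f:=\dG(\om)$, $N:=\dG(1)$ and $\phi(f):=a^*(f)+a(f)$. The Hamiltonian on $\cH:=L^2(\R^{3\nu})\otimes\cF$ is
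\begin{align}\label{H}
H=\sum_{j=1}^\nu\big(p_j+g\,\phi(A_{x_j})\big)^2+V+H_f,\qquad A_{y}(k):=\frac{\kappa(\om)}{\sqrt\om}\,e^{-ik\cdot y}\varepsilon(k).
\end{align}
Here $g>0$, the ultraviolet cut-off $\kappa\in C_0^\infty(\R)$ is real, and the real polarization vectors $\varepsilon(k)$ do not depend on $\om$. For small $g$, $H$ is self-adjoint on the domain of $H_0:=\Hat+H_f$. Let $E_0:=\inf\sigma(H)$.

Fix $E\in(0,\Sigma)$. Let $0=e_0<e_1<\dots<e_r$ be the eigenvalues of $\Hat$ in $[0,E]$ and $Q_0,\dots,Q_r$ their eigenprojections. Our second assumption is Fermi's golden rule:
\begin{itemize}
\item[(F)] If $1\le j\le r$ and $0\ne\varphi\in\Ran Q_j$, then there is $i<j$ such that the function $k\mapsto Q_i\sum_{m}A_{x_m}(k)\cdot p_m\,\varphi$ does not vanish almost everywhere on the sphere $|k|=e_j-e_i$.
\end{itemize}
Let $\chi_I$ be the characteristic function of a set $I$.

\begin{thm}\label{thm:N}[Photon number bound]
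Assume (V) and (F). There are $g_0,C>0$ such that, for $0<g<g_0$ and $\psi\in\Ran\chi_{(-\infty,E]}(H)\cap D(N^{1/2})$,
\begin{align}\label{N-bound}
\sup_{t\in\R}\|(N+1)^{1/2}e^{-itH}\psi\|\le C\|(N+1)^{1/2}\psi\|.
\end{align}
\end{thm}

For a one-photon state $f$, let $f_t:=e^{-it\om}f$.

\begin{thm}\label{thm:AC}[Asymptotic completeness]
Assume (V) and (F), and let $0<g<g_0$. Then $E_0$ is a simple eigenvalue, with normalized eigenvector $\Om\in\bigcap_mD(N^m)$. For every $\psi\in\Ran\chi_{(-\infty,E)}(H)$ and $\epsilon>0$ there are finitely many constants $c_i$ and one-photon states $f^{i,j}$ such that
\begin{align}\label{AC}
\limsup_{t\to\infty}\Big\|e^{-itH}\psi-e^{-itE_0}\sum_ic_i\,a^*(f^{i,1}_t)\cdots a^*(f^{i,m_i}_t)\,\Om\Big\|\le\epsilon .
\end{align}
\end{thm}

\medskip
{\it Earlier results.}
Completeness is known for the harmonic oscillator in the dipole approximation and small perturbations of it \cite{Arai,Spohn}. It is also known for massive bosons \cite{DG} and for interactions with an infrared cut-off \cite{FGS}. For massless bosons without such a cut-off, partial results and propagation estimates were obtained in \cite{Ger,BoFS}. The result of \cite{FS} assumes small coupling, the golden rule and a uniform bound on the photon number or on a related infrared observable. The last hypothesis was weakened in \cite{GK} to a condition on the distribution of $N$. It is not needed for the weakly coupled spin-boson model \cite{DK,DGK,FS}, in which the atom has finitely many levels and the coupling is linear in the field.

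What is new here is:

(a) a time-independent photon number bound for the Hamiltonian \eqref{H}, with minimal coupling and an ionization threshold;

(b) asymptotic completeness for \eqref{H} with no a priori hypothesis on the evolution;

(c) a proof that uses neither a polymer expansion nor a Mourre estimate.

\medskip
{\it Scope.}
If $E$ lies below the first excited level, then (F) is empty. Above that level (F) is a genuine assumption, which fails for levels that cannot decay by emitting one photon. We do not treat such levels, degenerate ground states or large $g$.

\medskip
{\it Time reversal.}
All arguments below apply equally to $t\to-\infty$, with the resolvent taken in the lower half-plane. We write them for $t\to+\infty$.

\medskip
{\it Approach.}
For comparison, the method of \cite{APSS}, which goes back to \cite{SS}, looks for a positive observable whose Heisenberg derivative is negative up to a remainder. An energy cut-off, pulled through the evolution, tames the unbounded coefficients. The time integral of the remainder is then a small multiple of a quantity of the type being estimated, and the estimate improves itself.

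For the free field such an observable is easy to find. Let $w$ be the one-photon weight of Section \ref{sec:dress}, which localizes near the atom. Then $\Phi:=\int_0^\infty e^{it\om}we^{-it\om}dt$ is bounded and
\[
i[H_f,\dG(\Phi)]=-\dG(w).
\]
With the interaction present, the remainder does not vanish on the ground state, and so it is not integrable in time.

We remove this obstacle by a unitary $U$ that maps the bare ground state to the true one and is almost local around the atom. After conjugation by $U$, the interaction annihilates the bare ground state. It is then bounded by $gD$, where the seminorm $D$ detects an excited atom or a photon near the atom. Passing to the Fourier transform in time, we show that $\av D:=(\int D^2dt)^{1/2}$ obeys
\begin{align}\label{scheme}
\av D\ls g^{-1}+g^{1/2}\av D .
\end{align}
The golden rule enters through an energy balance: an excited atom radiates, and only a finite amount of energy is available.

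\section{The ground state}\label{sec:gs}

{\it Definitions and notation.}
Choose $E<E_1<E_2<\Sigma$ such that $\Hat$ has no spectrum in $(E,E_2]$. Let
\[
\Ql:=Q_1+\dots+Q_r,\qquad \Qh:=1-Q_0-\Ql,\qquad \Om_0:=\varphi_0\otimes\vac .
\]
Fix $\Lambda>E_2+2$ with $\kappa=0$ on $[\Lambda-1,\infty)$. Photons with $\om\ge\Lambda$ do not interact and are absent at energies $\le E$. We therefore take $\fh:=L^2(\{\om<\Lambda\})$ as the one-photon space. For integers $l$, let
\[
|\xi|_l:=\|\x^l\xi\|,\qquad \|\xi\|_l:=|\Hat\xi|_l+|(H_f+1)\xi|_l .
\]
Constants may depend on such exponents. The coupling $g$ is always small.

We call a Hamiltonian {\it regular} if it has the form
\begin{align}\label{regular}
\sum_{\alpha=1}^{3\nu}\big(p_\alpha+g\phi(G_\alpha)+g^2b_\alpha\big)^2+g\phi(G_0)+g^2b_0+V+H_f=:H_0+gI,
\end{align}
with the following properties, uniformly in $g$. The functions $b_\alpha(x)$ are real, and they and their gradients are bounded. The form factors $G_\alpha(x,k)$ vanish for $\om\ge\Lambda-1$. For $|\beta|\le1$ and $j\le5$,
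\begin{align}\label{G}
|\partial_x^\beta G_\alpha|\ls\om^{-1/2},\qquad |\partial_\om^j\partial_x^\beta(\om^{-1/2}G_\alpha)|\ls\x^7 .
\end{align}
For a regular Hamiltonian we set
\[
M(k):=\sum_{\alpha\ge1}(G_\alpha p_\alpha+p_\alpha G_\alpha)+G_0,\qquad J(k):=[a(k),I].
\]
Thus $J(k)=M(k)+2g\sum_{\alpha\ge1} G_\alpha(k)(\phi(G_\alpha)+gb_\alpha)$, and $|J(k)\xi|_l\ls\om^{1/2}\|\xi\|_{l+7}$.

We first apply a Pauli--Fierz transformation with a cut-off, as in \cite{Sig}.

\begin{lemma}\label{lem:gauge}
Let $\vartheta_x(k):=\kappa\om^{-1/2}\sum_j(\varepsilon\cdot x_j)e^{-\om^2|x_j|^2}$ and $T:=e^{ig\phi(\vartheta_x)}$. Then $THT^*$ is regular. For $i<j$ and $\om=e_j-e_i$,
\begin{align}\label{onshell}
Q_iM(k)Q_j=2Q_i\textstyle\sum_mA_{x_m}(k)\cdot p_m\,Q_j .
\end{align}
\end{lemma}

\begin{proof}
The function $\vartheta_x$ is real, and $\|\vartheta_x\|+\|\nabla_x\vartheta_x\|\ls1$. We have $Tp_\alpha T^*=p_\alpha-g\phi(\partial_\alpha\vartheta)$ and $Ta(k)T^*=a(k)-ig\vartheta(k)$. This gives \eqref{regular} with
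\[
G_\alpha=A_\alpha-\partial_\alpha\vartheta,\qquad G_0=-i\om\vartheta,\qquad b_\alpha=2\,{\rm Im}\lan A_\alpha,\vartheta\ran,\qquad b_0=\lan\vartheta,\om\vartheta\ran,
\]
where $A_\alpha$ are the components of the $A_{x_j}$. Each $\om^{1/2}G_\alpha$ is bounded together with its $x$-gradient, is smooth in $\om$, and vanishes at $\om=0$. Taylor's formula gives \eqref{G}. Finally, $\vartheta$ contributes $-i[\Hat,\vartheta]-i\om\vartheta$ to $M(k)$, and this vanishes between $Q_i$ and $Q_j$ when $\om=e_j-e_i$.
\end{proof}

From now on $H$ denotes a regular Hamiltonian.

\begin{lemma}\label{lem:loc}
For $l\ge0$, ${\rm Re}\,z\le E_1$ and $\om>0$,
\begin{align}
&|I\xi|_l\ls\|\xi\|_l,\qquad \|(H_0-z)^{-1}\Qh\xi\|_l\ls|\xi|_l,\label{loc1}\\
&\|\chi_{(-\infty,E]}(H)\xi\|_l\ls\|\xi\|,\qquad \|(H-E_0+\om)^{-1}\xi\|_l\ls(1+\om^{-1})|\xi|_l .\label{loc2}
\end{align}
The required smallness of $g$ does not depend on $l$.
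\end{lemma}

\begin{proof}
The first bound follows from \eqref{G} and the standard estimate
\[
\|a^\#(G)\xi\|\ls\|(1+\om^{-1/2})G\|\,\|(H_f+1)^{1/2}\xi\|,
\]
together with its analogue for two fields.

Let $Q:=1-\Qh$. Then $H_0+E_2Q\ge E_2$, and the functions in $\Ran Q$ decay exponentially. The Combes--Thomas argument \cite{CT} gives $\beta_0>0$ with the following property. For every weight $\varrho=(1+\beta\x)^l$ with $\beta(l+1)\le\beta_0$, the operator $\varrho(H_0+E_2Q-z)^{-1}\varrho^{-1}$ maps $\cH$ into $D(H_0)$, uniformly in $l$ and ${\rm Re}\,z\le E_1$. This proves \eqref{loc1}. By a Neumann series, the same holds for $\hat R(z):=(H+E_2Q-z)^{-1}$.

Now use
\[
(H-z)^{-1}=\hat R(z)+E_2\hat R(z)Q(H-z)^{-1},\qquad |Q\xi|_l\ls\|\xi\|.
\]
With $z=E_0-\om$ this is the second bound in \eqref{loc2}. For the first, apply the identity on $\Ran\chi_{(-\infty,E]}(H)$ and integrate around $[E_0,E]$ inside ${\rm Re}\,z\le E_1$. The first term integrates to zero.
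\end{proof}

Existence of the ground state is well known \cite{BFS,GLL}, and the infrared gap used below is familiar from \cite{BFP}. We include the short arguments because we need the estimate \eqref{v}.

\begin{prop}\label{prop:gs}
$E_0$ is a simple eigenvalue. Its normalized eigenvector $\Om$, with $\lan\Om_0,\Om\ran>0$, satisfies for all $l,m\ge0$
\begin{align}
&|(N+1)^m(\Hat+1)(\Om-\Om_0)|_l\ls g,\label{moments}\\
&|E_0|\ls g^2,\qquad |\lan\varphi\otimes\vac,\Om\ran|\ls g^2\|\varphi\|\quad(\varphi\in\Ran\Ql).\label{g2}
\end{align}
Moreover, $a(k)\Om=h(k)\Om+v(k)$, where $h(k):=-g\om^{-1}\lan\Om,J(k)\Om\ran$ and
\begin{align}\label{v}
\|(\Hat+1)\partial_\om^jv(k)\|\ls g\,\om^{-1/3-j},\qquad j\le5 .
\end{align}
\end{prop}

\begin{proof}
{\it Infrared cut-off.} For small $\sigma>0$, let $H_\sigma$ be \eqref{regular} with the form factors multiplied by $\chi_{\{\om\ge\sigma\}}$, acting on states whose photons all have $\om\ge\sigma$. Let $E_\sigma:=\inf\sigma(H_\sigma)$, and let $J_\sigma$ be the corresponding commutator. Lemma \ref{lem:loc} holds for $H_\sigma$, uniformly in $\sigma$.

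Let $\psi$ be a unit vector in the spectral subspace $H_\sigma\le E_\sigma+\sigma/2$. Iterating the relation $(H_\sigma+\om)a(k)=a(k)H_\sigma-gJ_\sigma(k)$ gives, for $\om\ge\sigma$,
\[
a(k)\psi=-g\sum_{n\ge0}(H_\sigma-E_\sigma+\om)^{-n-1}J_\sigma(k)(H_\sigma-E_\sigma)^n\psi .
\]
Hence $\|a(k)\psi\|\ls g\om^{-1/2}$ and $\|N^{1/2}\psi\|\ls g$. Also $\|(1-Q_0)\psi\|^2\ls\lan\psi,H_0\psi\ran\ls g+\sigma$. So $|\lan\Om_0,\psi\ran|\ge1/2$ for every such $\psi$. The spectral subspace is therefore one-dimensional, spanned by a ground state $\Om_\sigma$.

Let $H'_\sigma$ be $H_\sigma$ plus the free energy of the photons with $\om<\sigma$, acting on $\cH$. Let $P_\sigma:=|\Om_\sigma\ran\lan\Om_\sigma|\otimes1$. By the above and \eqref{G},
\begin{align}\label{gap}
H_\sigma'-E_\sigma\ge\tfrac\sigma2(1-P_\sigma),\qquad \|(H-H'_\sigma)\xi\|\ls\sigma^{3/2}\|\xi\|_7 .
\end{align}
By \eqref{loc2} and the variational principle, $|E_\sigma-E_0|\ls\sigma^{3/2}$. Any weak limit point of $\Om_\sigma\otimes\vac$ as $\sigma\to0$ is then a non-zero eigenvector of $H$ with eigenvalue $E_0$.

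{\it Proof of \eqref{moments} and \eqref{g2}.} Let $\Om$ be any normalized ground state. The pull-through formula reads
\begin{align*}
\prod_{i=1}^ma(k_i)\,\Om=-g\Big(H-E_0+\sum_i\om_i\Big)^{-1}\Big(&\sum_iJ(k_i)\prod_{j\ne i}a(k_j)\\
&+\sum_{i<i'}[a(k_{i'}),J(k_i)]\prod_{j\ne i,i'}a(k_j)\Big)\Om .
\end{align*}
The double commutator is a function of $x$ of size $(\om_i\om_{i'})^{1/2}\x^{14}$. By \eqref{loc2} and induction on $m\ge1$,
\[
\|a(k_1)\cdots a(k_m)\Om\|_l\ls g\prod_i\om_i^{-1/2}.
\]
Hence $\|N^m(\Hat+1)\Om\|\ls g$. Next, $(H_0-E_0)(1-Q_0)\Om=-g(1-Q_0)I\Om$ and $|E_0|\ls g$, so \eqref{loc1} gives $\|(1-Q_0)\Om\|_l\ls g$. These two bounds and the Schwarz inequality give \eqref{moments}. Simplicity follows, because two orthogonal ground states cannot both be close to $\Om_0$.

For $\varphi\in\Ran Q_j$, we have $(e_j-E_0)\lan\varphi\otimes\vac,\Om\ran=-g\lan I(\varphi\otimes\vac),\Om\ran$. Up to $O(g)$, the vector $I(\varphi\otimes\vac)$ lies in the one-photon sector. So the right side is $O(g^2)$, which gives \eqref{g2}.

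{\it Proof of \eqref{v}.} Let $B:=\partial_\om^j(\om^{-1/2}J(k))$ with $j\le5$. We claim that
\begin{align}\label{holder}
\|\chi_{(E_0,E_0+\lambda]}(H)B\Om\|\ls\lambda^{1/6}.
\end{align}
It suffices to consider small $\lambda$. Put $\sigma=\lambda^{2/3}$. By \eqref{gap} and \eqref{loc2}, every unit vector $\psi$ with spectral support in $[E_0,E_0+\lambda]$ satisfies $\|(1-P_\sigma)\psi\|\ls\sigma^{1/4}$. This includes $\psi=\Om$.

Let $B_\sigma$ be $B$ with the cut-off inserted in its field operators. Then $\|(B-B_\sigma)\Om\|\ls\sigma^{3/2}$ and $\|P_\sigma B_\sigma\|\ls1$. Moreover, $P_\sigma B_\sigma P_\sigma=cP_\sigma$ for a number $c=O(1)$. Therefore
\[
\lan\psi,B\Om\ran=c\lan\psi,\Om\ran+O(\sigma^{1/4}),
\]
and \eqref{holder} follows.

Let $P$ be the projection onto $\Om$. By \eqref{holder}, for $n\ge1$,
\[
\|(H-E_0+1)(H-E_0+\om)^{-n}(1-P)B\Om\|\ls\om^{1/6-n}.
\]
The pull-through formula gives $v(k)=-g(H-E_0+\om)^{-1}(1-P)J(k)\Om$. Now \eqref{v} follows from the Leibniz rule.
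\end{proof}

We remove the coherent part $h$ by the Weyl operator $Z:=e^{a^*(h)-a(h)}$, for which $Z^*a(k)Z=a(k)+h(k)$. The Hamiltonian $Z^*HZ$ is again regular. Only the $b_\alpha$ and $G_0$ change, the latter by the $x$-independent function $-\lan\Om,J(k)\Om\ran$. In particular, \eqref{onshell} is preserved. The new ground state $Z^*\Om$ satisfies $a(k)Z^*\Om=Z^*v(k)$.

We rename this Hamiltonian $H$ and its ground state $\Om$, adjusting the phase. Then \eqref{onshell}, \eqref{moments} and \eqref{g2} hold, and
\begin{align}\label{aOm}
\|(\Hat+1)\partial_\om^j\,a(k)\Om\|\ls g\,\om^{-1/3-j},\qquad j\le5 .
\end{align}

\section{The dressing transformation}\label{sec:dress}

We represent the field as a half-infinite chain with the atom at its end, a device common in the physics of impurities (see \cite{CRHP}). Write $\fh=L^2((0,\Lambda),\om^2d\om;\fK)$ with $\fK:=L^2(S^2\times\{1,2\})$, and put $\om=\Lambda\sin^2(\theta/2)$. The map
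\[
f\mapsto f(y):=\sqrt{2/\pi}\int_0^\pi\sin(y\theta)\,\om\,(d\om/d\theta)^{1/2}f\,d\theta,\qquad y=1,2,\dots,
\]
identifies $\fh$ with $\ell^2(\mathbb N;\fK)$. In this representation
\[
(\om f)(y)=\tfrac\Lambda4\big(2f(y)-f(y+1)-f(y-1)\big),\qquad f(0)=0 .
\]
We fix the parameters
\[
s:=1.1,\qquad w(y):=y^{-2s},\qquad R_n:=2^n,\qquad \delta_n:=R_n^{-2.3},\qquad \ell:=14 .
\]
What matters is that $s>1$ and $2s<2.3<7/3$. Let $N_w:=\dG(w)$.

\begin{lemma}\label{lem:chain}
(a) For any self-adjoint $A$ on $\cH$ and $z\notin\R$, we have on $\cH\otimes\fh$
\begin{align}\label{LAP}
\|w^{1/2}(A+\om-z)^{-1}w^{1/2}\|\ls1 .
\end{align}
Moreover, $N_w\ls H_f$ and $N_w^2\ls(H_f+1)^2$.

(b) Let $|\mu|\le1/2$. If $f$ is Hilbert space valued, vanishes near $\om=\Lambda$ and satisfies $\|\partial_\om^jf\|\le\om^{\mu-j}$ for $j\le5$, then $\|f(y)\|\ls y^{-2\mu-7/2}$.
\end{lemma}

\begin{proof}
(a) For $z\notin[0,\Lambda]$, the kernel of $(\om-z)^{-1}$ is
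\[
\frac4\Lambda\,\frac{\zeta^{|y-y'|}-\zeta^{y+y'}}{\zeta^{-1}-\zeta}
\]
for some $|\zeta|<1$. Its modulus is at most $\frac4\Lambda\min(y,y')$. Since $\sum_yy\,w(y)<\infty$, this and the spectral theorem for $A$ give \eqref{LAP}. Letting $z\uparrow0$ gives $w\ls\om$. The bounds on $N_w$ follow, using also $w^2\le w$.

(b) The function multiplying $\sin(y\theta)$ has $j$-th derivative $O(\theta^{2\mu+5/2-j})$ and vanishes near $\pi$. Split the integral smoothly at $\theta\sim1/y$, and integrate by parts five times in the outer part.
\end{proof}

By Kato's theorem \cite{Kato}, the bound \eqref{LAP} implies
\begin{align}\label{smooth}
\begin{split}
&\int_\R\|w^{1/2}e^{-it(A+\om)}F\|^2dt\ls\|F\|^2,\\
&\Big\|\int e^{it(A+\om)}F(t)\,dt\Big\|^2\ls\int\|w^{-1/2}F(t)\|^2dt .
\end{split}
\end{align}

Let $\pi_n$ be the projection onto the sites $y\le R_n$, with $\pi_{-1}:=0$. Let $N_n:=\dG(\pi_n)$, and let $\Pi_n$ be the projection onto $N_n=0$. With $\cH_n:=L^2(\R^{3\nu})\otimes\cF(\pi_n\fh)$, we have $\cH=\cH_n\otimes\cF((1-\pi_n)\fh)$. An operator is {\it $n$-local} if it acts as the identity on the second factor.

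Define $\ba:D(N^{1/2})\to\cH\otimes\fh$ by $(\ba\xi)(k):=a(k)\xi$. For an operator $B$ on $\cH$, put $[\ba,B]:=\ba B-(B\otimes1)\ba$. If $B$ is $n$-local, then $[\ba,B]$ is $n$-local with values in $\cH\otimes\pi_n\fh$. We also use the norms
\[
[\xi]_l:=|\Hat\xi|_l+|(N_w+1)\xi|_l\ls\|\xi\|_l,\qquad \tn\xi_m:=|(N+1)^m(\Hat+1)\xi|_{2\ell}.
\]

\medskip
{\it Construction of $U$.}
For $n\ge0$, let $\Om^n\in\cH_n$ be the normalized component of $\Om$ with no photons beyond $R_n$. Let $\Om^{-1}:=\Om_0$. By \eqref{aOm} and Lemma \ref{lem:chain}(b) with $\mu=-1/3$,
\[
\|(\Hat+1)\dG(1-\pi_n)^{1/2}\Om\|\ls gR_n^{-7/3}.
\]
The operators $x$, $N$ and $N_n$ commute. So H\"older's inequality, applied to this bound and \eqref{moments}, gives for every $m$
\begin{align}\label{tails}
\tn{\Om^n-\Om^{n-1}}_m\ls g\delta_n .
\end{align}
Put $\alpha=\Om^{n-1}$, $\beta=\Om^n$ and $c=\lan\alpha,\beta\ran>0$. Let $V_n$ be the $n$-local unitary which rotates $\alpha$ into $\beta$:
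\begin{align}\label{Vn}
V_n:=1+\Big(|\beta-\alpha\ran\lan\alpha|-\frac{|\alpha+\beta\ran\lan\beta-c\alpha|}{1+c}\Big)\otimes1 .
\end{align}
By \eqref{tails}, $V_n^{\pm1}-1=O(g\delta_n)$ on $\cH$, on $D(N^m)$ and in the norms $\tn\cdot_m$. Hence $U_n:=V_n\cdots V_0$ converges in all these senses to a unitary $U=1+O(g)$. Since $U_n\Om_0=\Om^n\otimes\vac$, we have $U\Om_0=\Om$. Define
\begin{align}\label{tH}
\tH:=U^*(H-E_0)U=:H_0+W,\qquad S:=[\ba,W].
\end{align}
Then $\tH\ge0$, and $W\Om_0=0$ and $S\Om_0=0$. The next lemma is proved in Appendix \ref{sec:comm}.

\begin{lemma}\label{lem:exp}
$U$ and $U^*$ are bounded in the norms $\|\cdot\|_0$ and $\|\cdot\|_\ell$. There are $n$-local operators $I_n$ and $W_n$, $n\ge0$, such that $I=\sum I_n$, $W=gI-E_0+\sum W_n$ and
\begin{align}
&|I_n\xi|_l+|[\ba,I_n]\xi|_l\ls\delta_n[\xi]_{l+\ell}\qquad(|l|\le\ell),\label{In}\\
&|W_n\xi|_\ell+|[\ba,W_n]\xi|_\ell\ls g\delta_n\big([\xi]_0+\|N_n^{1/2}\xi\|\big).\label{Wn}
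\end{align}
\end{lemma}

Since $N_n\le R_n^{2s}N_w$, it follows that $\|W\xi\|+\|S\xi\|\ls g\|\xi\|_0$. Here we used that $[\ba,I]$ is $H_0$-bounded, by the first bound in \eqref{G}. In particular, $\tH$ and $H_0$ have equivalent graph norms. Also $S=\sum S_n$, where $S_n:=[\ba,gI_n+W_n]$ satisfies
\begin{align}\label{Sn}
\|w^{-1/2}S_n\xi\|\le R_n^s\|S_n\xi\|\ls g\delta_nR_n^s\big([\xi]_\ell+\|N_n^{1/2}\xi\|\big).
\end{align}

We now define the seminorms announced in Section \ref{sec:results}:
\[
D_f(\xi):=\|(H_f+1)w^{1/2}\ba\xi\|,\qquad D(\xi):=D_f(\xi)+\|\Ql\xi\|+\|\Qh\xi\|_\ell .
\]
By Lemma \ref{lem:chain}(a), $\|(N_w+1)N_w^{1/2}\xi\|\ls D_f(\xi)$. Since $1-\Pi_n\le N_n$, we obtain
\begin{align}\label{detect}
\|N_n^{1/2}\xi\|+\|(N_w+1)(1-\Pi_n)\xi\|\ls R_n^sD_f(\xi).
\end{align}

The following proposition is the purpose of the dressing. It bounds the interaction by the local excitations, with no additive constant. We regard $M$ as a map into $\cH\otimes\fh$.

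\begin{prop}\label{prop:rem}
For $\xi$ with $\|\xi\|_\ell+D_f(\xi)<\infty$,
\begin{align}
&|W\xi|_\ell+\|w^{-1/2}S\xi\|\ls gD(\xi),\label{rem1}\\
&\|w^{-1/2}(S-gM\Ql)\xi\|\ls g^{3/2}\|\Ql\xi\|+g^{1/2}D_f(\xi)+g\|\Qh\xi\|_\ell .\label{rem2}
\end{align}
\end{prop}

\begin{proof}
We treat $\Qh\xi$, $Q_0\xi$ and $\Ql\xi$ separately. Note that $\sum_n\delta_nR_n^{2s}<\infty$. For $\xi\in\Ran\Qh$, both bounds follow from \eqref{loc1}, \eqref{Wn} and \eqref{Sn}.

On $\Ran(Q_0+\Ql)$ we have $[\xi]_l\ls\|(N_w+1)\xi\|$ for all $l$. Let $B$ be either $\x^\ell W$ or $w^{-1/2}S$. Then on this subspace $B=\sum B_n$ with $n$-local $B_n$, and
\begin{align}\label{Bn}
\|B_n\xi\|\ls g\delta_nR_n^s\big(\|(N_w+1)\xi\|+\|N_n^{1/2}\xi\|\big).
\end{align}
Together with \eqref{detect} and $\|N_w\xi\|\ls D_f(\xi)$, this proves \eqref{rem1} for $\xi\in\Ran\Ql$.

{\it The case $\xi\in\Ran Q_0$.} With $B_{\le n}:=\sum_{m\le n}B_m$, summation by parts gives
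\[
B_{\le L}\,\xi=\sum_{n\le L}B_n(1-\Pi_n)\xi+\sum_{n<L}B_{\le n}(\Pi_n-\Pi_{n+1})\xi+B_{\le L}\Pi_L\xi .
\]
By \eqref{Bn} and \eqref{detect}, the first sum is $O(gD_f(\xi))$. On $\Ran Q_0\Pi_n$, the $n$-local operator $B_{\le n}$ has norm $\|B_{\le n}\Om_0\|$. Since $B\Om_0=0$,
\[
\|B_{\le n}\Om_0\|=\Big\|\sum_{m>n}B_m\Om_0\Big\|\ls g\delta_nR_n^s .
\]
So the second sum is $O(gD_f(\xi))$ by \eqref{detect}, and the last term tends to $0$ as $L\to\infty$. Thus $\|B\xi\|\ls gD_f(\xi)$, which proves both bounds in this case.

{\it Proof of \eqref{rem2} for $\xi\in\Ran\Ql$.} Let $\zeta=\varphi\otimes\vac$, where $\varphi\in\Ran Q_j$ is normalized and $j\ge1$. By \eqref{g2}, $\lan\Om^n,\zeta\ran=O(g^2)$ for all $n$. For $n\ge1$, the vector $\beta-c\alpha$ in \eqref{Vn} has no vacuum component. Hence $\tn{(V_n-1)\zeta}_2\ls g^2\delta_n$ for all $n\ge 0$, and so $\tn{(U-1)\zeta}_2\ls g^2$. We have
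\[
W\zeta=U^*\big((H-E_0-e_j)(U-1)\zeta+(gI-E_0)\zeta\big).
\]
Thus $W\zeta=gI\zeta+O(g^2)$ in $D(N^{1/2})$. Applying $\ba$ gives
\begin{align}\label{first}
\|(S-gM)\zeta\|\ls g^2 .
\end{align}

Now let $B_n:=w^{-1/2}(S_n-g(\pi_n-\pi_{n-1})M)$. By \eqref{G} and Lemma \ref{lem:chain}(b), $B_n$ again obeys \eqref{Bn}. For any $L$, \eqref{detect} gives
\[
\sum_{n>L}\|B_n\xi\|+\|B_{\le L}(1-\Pi_L)\xi\|\ls gR_L^{-s}\|\xi\|+gR_L^sD_f(\xi).
\]
On $\Ran\Ql\Pi_L$, the norm of $B_{\le L}$ equals its norm on the finite-dimensional space $(\Ran\Ql)\otimes\vac$. Its values lie in $\cH\otimes\pi_L\fh$. So by \eqref{first}, this norm is $O(R_L^s(g^2+g\delta_L))$. Choosing $L$ with $R_L^s$ of order $g^{-1/2}$ gives \eqref{rem2}.
\end{proof}

\section{The propagation estimate}\label{sec:prop}

Let $\tilde E:=E-E_0$, $\xi_t:=e^{-it\tH}\xi$ and
\[
\cD:=\Ran\chi_{[0,\tilde E]}(\tH)\cap D(N^{1/2}).
\]
By \eqref{tH}, we have the pull-through relation
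\begin{align}\label{PT}
\ba\tH=(\tH+\om)\ba+S .
\end{align}
It holds on $D(H_0)$ when tested against $\zeta\otimes f$ with $\zeta\in D(H_0)$ and $f\in D(w^{-1/2})$. For such $f$, the operator $a(f)$ is $H_f^{1/2}$-bounded, and $\om$ acts boundedly on $D(w^{-1/2})$. Differentiating $\lan\zeta_t,a(f_t)\xi_t\ran$, we find for $\xi\in D(H_0)\cap D(N^{1/2})$ that $\xi_t\in D(N^{1/2})$ and
\begin{align}\label{duhamel}
e^{it(\tH+\om)}\ba\xi_t=\ba\xi-i\int_0^te^{i\tau(\tH+\om)}S\xi_\tau\,d\tau .
\end{align}
In particular, $\|N^{1/2}\xi_t\|$ grows at most linearly. So $C_0^\infty$ functions of $\tH$ preserve $D(H_0)\cap D(N^{1/2})$. It follows that the closure of $\cD$ contains
\[
\cH_E:=\Ran\chi_{[0,\tilde E)}(\tH).
\]

We also have the a priori bound
\begin{align}\label{apriori}
\|\zeta\|_\ell+D(\zeta)\ls\|\zeta\|\qquad\text{for }\zeta\in\Ran\chi_{[0,\tilde E]}(\tH).
\end{align}
The bound on $\|\zeta\|_\ell$ comes from \eqref{loc2} and Lemma \ref{lem:exp}. For $D_f$, use \eqref{PT} in the form
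\[
\tH w^{1/2}\ba\zeta=w^{1/2}\ba\tH\zeta-(w^{1/2}\om w^{-1/2})w^{1/2}\ba\zeta-w^{1/2}S\zeta,
\]
together with $N_w\ls H_f$.

Here is our main estimate.

\begin{prop}\label{prop:main}
Assume (V) and (F). For small $g$ and $\xi\in\cD$,
\begin{align}\label{main}
\int_0^\infty D(\xi_t)^2dt\ls g^{-2}\|(N+1)^{1/2}\xi\|^2 .
\end{align}
\end{prop}

\begin{proof}
Normalize $\|(N+1)^{1/2}\xi\|=1$. Let $0<\eta\le g$, $z=\lambda+i\eta$ and $u:=(\tH-z)^{-1}\xi$. The seminorm $D$ is equivalent to a Hilbertian one. By Plancherel's theorem, it therefore suffices to show that $\int_\R D(u)^2d\lambda\ls g^{-2}$, uniformly in $\eta$.

For $\lambda\notin[-1,E_1]$, \eqref{apriori} gives $D(u)\ls(1+|\lambda|)^{-1}$. We denote by $\av\cdot$ the norm in $L^2([-1,E_1],d\lambda)$. By \eqref{apriori}, $X:=\av{D(u)}$ is finite. We estimate the three parts of $D$ in turn.

\smallskip
{\it Photons near the atom.} By \eqref{duhamel},
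\begin{align}\label{au}
\ba u=(\tH+\om-z)^{-1}(\ba\xi-Su).
\end{align}
We have $D_f(u)\ls\|(\tH+1)w^{1/2}\ba u\|$. On the spectral subspace $\tH>E_1+1$ of the first factor, the operator $(\tH+1)(\tH+\om-z)^{-1}$ is bounded. On its complement $\tH$ is bounded, and we use \eqref{smooth} for the term $\ba\xi$ and \eqref{LAP} for the term $Su$. With \eqref{rem1}, this gives
\begin{align}\label{step1}
\av{D_f(u)}\ls1+\av{w^{-1/2}Su}\ls1+gX .
\end{align}

\smallskip
{\it High atomic energies.} We have
\begin{align}\label{H0u}
(H_0-z)u=\xi-Wu .
\end{align}
So \eqref{loc1}, \eqref{apriori} and \eqref{rem1} give
\begin{align}\label{step2}
\av{\|\Qh u\|_\ell}\ls1+gX .
\end{align}

\smallskip
{\it Excited levels.} Fix $0\le i<j\le r$. Choose a real $f\in C_0^\infty((0,\Lambda))$ with $f(e_j-e_i)=1$ and $f(e_l-e_i)=0$ for $l\neq j$. For self-adjoint $A$, define $\cT_A:\cH\otimes\fh\to\cH\otimes\fK$ by
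\begin{align}\label{TA}
\begin{split}
\cT_AF&:=\int f(\om)\,{\rm Im}(A+\om-z)^{-1}F(\om)\,\om^2d\om\\
&=\frac12\int_\R e^{-\eta|\tau|}e^{-i\tau(A-\lambda)}\int f(\om)e^{-i\tau\om}F(\om)\,\om^2d\om\,d\tau .
\end{split}
\end{align}
It satisfies
\begin{align}\label{Tbounds}
\|\cT_AF\|\ls\|w^{-1/2}F\|,\qquad \|\cT_AF\|\ls\eta^{1/2}\|\om^{1/2}(A+\om-z)^{-1}F\| .
\end{align}
The first bound follows from \eqref{LAP}, since $f\in D(w^{-1/2})$. The second is the Schwarz inequality in $\om$, in the spectral representation of $A$.

By Plancherel's theorem and conservation of energy,
\[
\eta\av{\om^{1/2}\ba u}^2\le2\pi\eta\int_0^\infty e^{-2\eta t}\|H_f^{1/2}\xi_t\|^2dt\ls1 .
\]
Also $\eta\av{(\tH+\om-z)^{-1}\ba\xi}^2\ls1$. Hence \eqref{au} and the second bound in \eqref{Tbounds} give $\av{\cT_{\tH}Su}\ls1$. This is the energy balance. We combine it with the first bound in \eqref{Tbounds} and with \eqref{rem2}, \eqref{step1} and \eqref{step2}:
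\begin{align}\label{balance}
g\,\av{\cT_{\tH}M\Ql u}\ls1+g^{3/2}X .
\end{align}

We now compute the left side to leading order. Let $m(\tau):=\int fe^{-i\tau\om}M\,\om^2d\om$. By \eqref{G}, $\|m(\tau)\Ql\|\ls(1+|\tau|)^{-5}$. Let $\Xi:=(H_f+1)^{-1}$. Since $\|WQ_i\Xi\|\ls g$, Duhamel's formula gives
\[
\|\Xi Q_i(e^{-i\tau\tH}-e^{-i\tau H_0})\|\ls g|\tau| .
\]
So we may replace $\tH$ by $H_0$ in $\Xi Q_i\cT_{\tH}M\Ql u$, at the cost $O(gD(u))$. By \eqref{H0u}, \eqref{rem1} and $\eta\le g$,
\begin{align}\label{shell}
\|(H_f+e_l-\lambda)Q_lu\|\ls1+gD(u),\qquad 1\le l\le r .
\end{align}
So in \eqref{TA} we may also replace $e^{-\eta|\tau|}e^{-i\tau(H_f-\lambda)}Q_lu$ by $e^{i\tau e_l}Q_lu$, at the cost $O(1+gD(u))$. The remaining integral over $\tau$ sets $\om=e_l-e_i$. By the choice of $f$, only $l=j$ contributes:
\[
\Xi Q_i\cT_{\tH}M\Ql u=\pi\,\om^2Q_iM(k)Q_j\Xi u\,\big|_{\om=e_j-e_i}+O(1+gD(u)).
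\]

We sum the squared norms over $i<j$. By \eqref{onshell} and (F), and since $Q_j$ has finite rank, the main terms dominate a positive multiple of $\|Q_j\Xi u\|^2$. Moreover, $\|Q_ju\|\ls\|Q_j\Xi u\|+\|(H_f+e_j-\lambda)Q_ju\|$ for $\lambda\in[-1,E_1]$. Thus \eqref{balance} and \eqref{shell} give
\begin{align}\label{step3}
\av{\Ql u}\ls g^{-1}+g^{1/2}X .
\end{align}

Adding \eqref{step1}, \eqref{step2} and \eqref{step3}, we obtain $X\ls g^{-1}+g^{1/2}X$, which is \eqref{scheme}. Since $X<\infty$, we conclude that $X\ls g^{-1}$ for small $g$.
\end{proof}

\section{Proofs of Theorems \ref{thm:N} and \ref{thm:AC}}\label{sec:proofs}

The original Hamiltonian \eqref{H} equals $\mathcal U(\tH+E_0)\mathcal U^*$, where $\mathcal U:=T^*ZU$. Each of the three factors of $\mathcal U$ is bounded on every $D(N^m)$, together with its inverse, uniformly in $g$. For $T$ and $Z$ this holds because they shift $a(k)$ by functions of bounded norm.

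\begin{proof}[Proof of Theorem \ref{thm:N}]
Let $\xi\in\cD$. By \eqref{rem1} and \eqref{main},
\begin{align}\label{source}
\int_0^\infty\|w^{-1/2}S\xi_t\|^2dt\ls\|(N+1)^{1/2}\xi\|^2 .
\end{align}
Inserting this in \eqref{duhamel} and using \eqref{smooth}, we get
\[
\|N^{1/2}\xi_t\|=\|\ba\xi_t\|\ls\|(N+1)^{1/2}\xi\|.
\]
Conjugation by $\mathcal U$ gives \eqref{N-bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AC}]
The statements about the ground state follow from Proposition \ref{prop:gs}. By \eqref{source}, \eqref{smooth} and \eqref{duhamel}, the limit
\[
\ba_+\xi:=\lim_{t\to\infty}e^{it(\tH+\om)}\ba\xi_t
\]
exists for $\xi\in\cD$. It is bounded with respect to the norm of $D(N^{1/2})$, and $\ba_+\xi_\tau=e^{-i\tau(\tH+\om)}\ba_+\xi$. Integrating this identity against a Schwartz function of $\tau$ shows that $\ba_+\xi$ lies in the spectral subspace $\tH+\om\le\tilde E$. Since $\om>0$ almost everywhere, $\ba_+\xi\in\cH_E\otimes\fh$.

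Let $\Theta_m(t):=Q_0\chi_{\{m\}}(N)e^{itH_0}e^{-it\tH}$. We show by induction on $m$ that $\Theta_m(t)$ converges strongly on the closure of $\cD$. For $m=0$, it equals $|\Om_0\ran\lan\Om_0|$ for all $t$. For $m\ge1$ and $\xi\in\cD$,
\[
\ba\,\Theta_m(t)\xi=(\Theta_{m-1}(t)\otimes1)\,e^{it(\tH+\om)}\ba\xi_t .
\]
The right side converges, by the induction hypothesis and because $\ba_+\xi\in\cH_E\otimes\fh$. On the $m$-photon sector, $m^{-1/2}\ba$ is an isometry. So $\Theta_m(t)\xi$ converges, and the contractions $\Theta_m(t)$ converge on the closure of $\cD$.

For $\xi\in\cD$, the sectors $N>m$ contribute $O(m^{-1/2})$ uniformly in $t$, by the photon number bound. Hence $Q_0e^{itH_0}\xi_t$ converges. Then $\|(1-Q_0)\xi_t\|^2$ has a limit, which is $0$ by \eqref{main}. By density, for every $\xi\in\cH_E$ there is $\Psi\in\cF$ with
\begin{align}\label{free}
\lim_{t\to\infty}\|\xi_t-\varphi_0\otimes e^{-itH_f}\Psi\|=0 .
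\end{align}

We approximate $\Psi$ within $\epsilon$ by a linear combination of vectors $a^*(f^1)\cdots a^*(f^m)\vac$. With $C_t:=a^*(f^1_t)\cdots a^*(f^m_t)$, it remains to show that
\begin{align}\label{commute}
\|\mathcal UC_t\Om_0-C_t\,\mathcal U\Om_0\|\to0\qquad(t\to\infty).
\end{align}
We move the factors of $\mathcal U$ through $C_t$ one at a time.

Since $U_n\to U$ on $D(N^m)$, we may replace $U$ by $U_n$, with an error that is small uniformly in $t$. By the Riemann--Lebesgue lemma, $\|\pi_nf^j_t\|\to0$. The operators $a^*((1-\pi_n)f^j_t)$ commute with $U_n$. This deals with $U$.

Conjugation by $Z$ or $T$ changes $a^*(f^j_t)$ by a multiple of $\lan h,f^j_t\ran$ or $\lan\vartheta_x,f^j_t\ran$. These are bounded and tend to $0$, the latter for each $x$. Dominated convergence completes the proof of \eqref{commute}.

Since $\mathcal U\Om_0$ is the ground state of \eqref{H}, \eqref{free} and \eqref{commute} give \eqref{AC}.
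\end{proof}

\appendix
\section{Commutator estimates}\label{sec:comm}

In this appendix we prove Lemma \ref{lem:exp}. Given norms $q_1$ and $q_2$, we say that $B$ {\it has size $c$ from $q_1$ to $q_2$} if
\[
q_2(B\xi)+q_2([\ba,B]\xi)\ls c\,q_1(\xi).
\]
All our norms are equivalent to Hilbertian ones, and so they extend to $\cH\otimes\fh$. By the Leibniz rule, sizes multiply under composition.

\medskip
{\it The interaction.}
Let $I^{(n)}$ be $I$ with each $G_\alpha$ replaced by $\pi_nG_\alpha$. Put $I_0:=I^{(0)}$ and $I_n:=I^{(n)}-I^{(n-1)}$ for $n\ge1$. By \eqref{G} and Lemma \ref{lem:chain}(b) with $\mu=1/2$,
\[
\|w^{-1/2}(1-\pi_{n-1})\partial_x^\beta G_\alpha\|\ls R_n^{s-4}\x^7\le\delta_n\x^7,\qquad|\beta|\le1 .
\]
Every term of $I_n$ contains at most two factors from among the fields and the $p_\alpha$, and at most one $p_\alpha$. For $n\ge1$, it contains a form factor in the range of $\pi_n-\pi_{n-1}$. The commutator with $\ba$ replaces one field by its form factor. Now \eqref{In} follows from
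\[
\|a^\#(G)\xi\|\ls\|w^{-1/2}G\|\,\|(N_w+1)^{1/2}\xi\|,
\]
its analogue for two fields, and $|p\,(N_w+1)^{1/2}\xi|_l\ls[\xi]_l$.

\medskip
{\it Operators of local rank one.}
Let $K=|\alpha\ran\lan\beta|\otimes1$ with $\alpha,\beta\in\cH_n$, and let $c:=\tn\alpha_2\tn\beta_2$. We have
\[
[\ba,K]=\big(|\ba\alpha\ran\lan\beta|-|\alpha\ran\lan\beta|\,\ba\big)\otimes1,
\]
where on the right $\ba$ acts in $\cH_n$. The operator $\lan\beta|\ba$ has norm at most $\|(N+1)^{1/2}\beta\|$. The part of $N_w$ coming from sites beyond $R_n$ commutes with $K$. Hence
\begin{align}\label{K1}
K\text{ has size $c$ from $|\cdot|_{-\ell}$ to $|\cdot|_\ell$, and from $[\cdot]_0$ to $[\cdot]_{2\ell}$.}
\end{align}

Write $H_f=\dG(\pi_n\om\pi_n)+\dG((1-\pi_n)\om(1-\pi_n))+Y$, where $Y$ is the hopping between the sites $R_n$ and $R_n+1$. The second term commutes with $K$. The first term is bounded by $\Lambda N_n$. Both it and $\Hat$ act on $\cH_n$, so they can be absorbed into $\alpha$ or $\beta$.

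Let $N'$ be the number of photons at the site $R_n+1$. It commutes with $K$. The operator $Y$ changes $N_n$ and $N'$ by one each, and
\[
\|Y\xi\|+\|[\ba,Y]\xi\|\ls\|(N_n+1)^{1/2}(N'+1)^{1/2}\xi\| .
\]
In $YK$ and $KY$, the powers of $N_n$ are absorbed into $\alpha$ and $\beta$. Since $N'\le N_{n+1}$, we conclude that $[\Hat,K]$ and $[H_f,K]$ are $(n+1)$-local, and that
\begin{align}\label{K2}
[\Hat,K]\text{ and }[H_f,K]\text{ have size $c$ from $\|(N_{n+1}+1)^{1/2}\,\cdot\|$ to $|\cdot|_\ell$.}
\end{align}

\medskip
{\it End of the proof of Lemma \ref{lem:exp}.}
We have $U=1+\sum_{n\ge0}K_n$, where $K_n:=(V_n-1)U_{n-1}$ and $U_{-1}:=1$. The operators $U_{n-1}^*$ are $n$-local and uniformly bounded in $\tn\cdot_2$. So by \eqref{tails} and \eqref{Vn}, each $K_n$ and $K_n^*$ is a sum of two operators of the form just considered, with $c\ls g\delta_n$.

By \eqref{K1}, \eqref{K2} and $N_{n+1}\ls R_n^{2s}H_f$, the operators $K_n$ and $K_n^*$ have norm $O(g\delta_nR_n^s)$ with respect to $\|\cdot\|_0$ and $\|\cdot\|_\ell$. This is summable, which proves the first claim.

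On $D(H_0)$ we now have
\[
W-gI+E_0=U^*[H,U]=\Big(1+\sum_jK_j^*\Big)\sum_n\Big([H_0,K_n]+g\sum_m[I_m,K_n]\Big).
\]
By \eqref{In} and \eqref{K1}, both $I_mK_n$ and $K_nI_m$ have size $g\delta_m\delta_n$ from $[\cdot]_0$ to $|\cdot|_\ell$. The terms $[H_0,K_n]$ are covered by \eqref{K2}. A factor $K_j^*$ has size $g\delta_j$ from $|\cdot|_\ell$ to itself.

Expand the product, and let $W_L$ be the sum of the terms in which the largest of the indices $j$, $n+1$, $m$ present equals $L$. Then $W_L$ is $L$-local. Since the $\delta_n$ decay geometrically, the sizes of its terms add up to $O(g\delta_L)$. This is \eqref{Wn}. \qed

\end{document}
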